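\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\newcommand{\bG}{\mathbf G}
\newcommand{\FR}{\mathrm{FR}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}

\title{Arithmeticity of the Homology Representations of Automorphism Groups of Free and Right-Angled Artin Groups}
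\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Grunewald and Lubotzky, and later Malestein, produced virtual arithmetic quotients of $\Aut(F_n)$ and of the automorphism group of a right-angled Artin group $A_\Gamma$ from the homology of specially chosen finite covers. We treat arbitrary finite regular covers. For every $n\geq 3$, the image of $\Aut(F_n)$ on each isotypic component of the homology of each such cover is arithmetic. For right-angled Artin groups, either $\Out(A_\Gamma)$ is large or the image on the entire first homology of every such cover is arithmetic, provided that $\Gamma$ has no independent domination class whose size lies in a fixed finite range. Both results come from a theorem on free products in which partial conjugations may act nontrivially.
\end{abstract}

\section{Introduction}

Let $R$ be a finite index normal subgroup of a finitely generated group $\Pi$, and let $q\colon \Pi\to G=\Pi/R$ be the quotient map. The group $\Aut(\Pi;R)=\{\varphi \mid q\circ\varphi=q\}$ has finite index in $\Aut(\Pi)$, and it acts on $\HH_1(R;\Q)$ by $\Q[G]$-module automorphisms. The basic question about this action is whether its image is \emph{arithmetic}, that is, of finite index in the integer points of its Zariski closure.

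Grunewald and Lubotzky \cite{GL} determined the image for $\Pi=F_n$ when $R$ contains a primitive element. Malestein \cite{Mal} handled some subgroups $R$ with no primitive element and passed to right-angled Artin groups $A_\Gamma$. His results concern a quotient of the homology coming from a map of $A_\Gamma$ onto a free group. They need conditions on the cover, and conditions on $\Gamma$ which make partial conjugations essentially invisible. In this paper we put no condition on the cover, and we consider all of $\HH_1(R;\Q)$.

\subsection{New results for $\Aut(F_n)$}

The algebra $\Q[G]$ is a product of simple algebras $B$. We write $M_B$ for the $B$-isotypic component of a $\Q[G]$-module $M$. We call $B$ \emph{trivial} if it is the factor $\Q$ belonging to the trivial representation. The symbol $\SL$ refers to reduced norm $1$.

\begin{theorem}\label{thm:free}
Let $n\geq 3$ and let $R<F_n$ be any finite index normal subgroup. Let $B$ be a nontrivial simple factor of $\Q[F_n/R]$ and let $\mc O$ be an order in $B$. Then the image of $\Aut(F_n;R)$ on $\HH_1(R;\Q)_B\cong B^{n-1}$ is commensurable with $\SL_{n-1}(\mc O^{op})$. If $n\geq4$, the image on $\HH_1(R;\Q)$ is commensurable with the product of these groups and $\SL_n(\Z)$.
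\end{theorem}

\begin{remark}
The bound $n\geq 3$ is sharp, since for $n=2$ the image virtually preserves the intersection form on a cover of the punctured torus. When $n=3$, several of the groups $\SL_2(\mc O^{op})$ can have real rank one, and we do not determine whether the image has finite index in their product.
\end{remark}

\subsection{Main theorem}

A vertex $v$ of a finite graph $\Gamma$ \emph{dominates} $w$, written $v\geq w$, if $\lk(w)\subseteq\st(v)$. The equivalence classes of this preorder are the \emph{domination classes}. Each is a clique or an independent set. A group is \emph{large} if a finite index subgroup maps onto a nonabelian free group. A large group virtually maps onto every finitely generated group, so no general restriction on its linear images can be expected. Our main theorem says that, for most graphs, largeness is the only obstacle.

\begin{theorem}\label{thm:main}
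There is an absolute constant $m_0$ with the following property. Let $\Gamma$ be a finite graph having no independent domination class $W$ with $4\leq |W|<m_0$. Then at least one of the following holds.
\begin{enumerate}
\item $\Out(A_\Gamma)$ is large.
\item For every finite index normal subgroup $R<A_\Gamma$, the image of $\Aut(A_\Gamma;R)$ in $\GL(\HH_1(R;\Q))$ is arithmetic. The identity component of its Zariski closure, modulo the unipotent radical, is isogenous to a product of groups $\SL_N(D)$ with $N\geq 3$ and $D$ a division algebra over $\Q$.
\end{enumerate}
\end{theorem}

We would like to drop the hypothesis on domination classes, but we have not been able to. Section \ref{sec:conditions} isolates the one statement that is missing.

\subsection{Relative automorphism groups}\label{sub:relative}

Both theorems rest on a result about free products
$$\Pi=\Pi_1*\dots*\Pi_k*F_m,\qquad F_m=\langle x_1,\dots,x_m\rangle,$$
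with the $\Pi_i$ nontrivial and finitely generated. We call the $\Pi_i$ \emph{factors} and the $x_j$ \emph{letters}. An \emph{elementary automorphism} changes one letter or factor and fixes the others. It inverts a letter, multiplies a letter on one side by $w$, or conjugates a factor by $w$, where $w$ lies in the subgroup generated by the other letters and factors. These automorphisms generate the Fouxe-Rabinovitch group $\FR$. Adding the automorphisms of the individual factors gives a group $\FR^+$.

For a finite index normal subgroup $R<\Pi$, let $H$ be the quotient of $\HH_1(R;\Q)$ by the classes of those elements of $R$ which are conjugate into a factor. Equivalently, $H$ is the rational first homology of the quotient of the Bass--Serre tree by $R$. Let $\bG_B$ be the algebraic $\Q$-group of $B$-automorphisms of $H_B$ of reduced norm $1$.

\begin{theorem}\label{thm:product}
Let $m\geq 3$ and $\FR\leq\mc A\leq\FR^+$. Let $R<\Pi$ be a finite index normal subgroup, and let $B$ be a simple factor of $\Q[\Pi/R]$. Then the image of $\mc A\cap\Aut(\Pi;R)$ on $H_B$ is commensurable with $\bG_B(\Z)$ if any of the following holds.
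\begin{enumerate}
\item $k=0$.
\item $m\geq m_0$.
\item The subgroup generated by the factors and some $m-2$ letters fixes no nonzero element of $B$.
\end{enumerate}
\end{theorem}

\subsection{Other related work}

For $n\geq 4$, Malestein's results \cite{Mal} give the first assertion of Theorem \ref{thm:free} when two elements $x$ of some basis have $q(x)-1$ invertible in $B$. For $n=3$ he also needs each pair of basis elements to generate $G$, and $B$ not to be a division algebra. Analogues for mapping class groups, for abelian and for redundant covers, are in \cite{Loo, GLLM}. The recent preprints \cite{RVI, BW} study a different question, the image of $\Inn(F_n)$ under arbitrary linear representations.

Like these earlier arithmeticity results, ours is proved by finding unipotents. Malestein enlarges his supply of unipotents by iterated commutators. We use instead a positivity lemma, together with a partial conjugation trick similar to the one in Day and Putman's Birman exact sequence \cite{DP}. This yields a full unipotent radical for any cover. We also rely on the restriction maps of Day and Wade \cite{DW}, on a theorem of Boggi, Putman and Salter \cite{BPS}, and on the Kazhdan constants of Kaluba, Kielak and Nowak \cite{KKN}. The use of a double cover to prove largeness comes from \cite{GL, GS}. In Section \ref{sec:span} we borrow from Formanek and Procesi \cite{FP} the observation that a diagonal group of transvections is conjugate to a single one, and from Wang \cite{Wang} the use of the logarithm map to linearize an action.

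\subsection{Outline of paper}

Section \ref{sec:reduction} reduces Theorem \ref{thm:main} to free products. Section \ref{sec:reps} sets up the representations and states two technical theorems. Sections \ref{sec:upper}, \ref{sec:lower} and \ref{sec:three} prove the first, and Section \ref{sec:span} proves the second. The main theorems are deduced in Section \ref{sec:proofs}, and Section \ref{sec:conditions} discusses the condition on $\Gamma$.

\section{Reducing to free products}\label{sec:reduction}

Let $A$ be a right-angled Artin group. The finite index subgroup $\Out^0(A)<\Out(A)$ is generated by inversions, transvections and partial conjugations. A \emph{special} subgroup is one generated by vertices. For a family $\mc G$ of proper special subgroups, $O=\Out^0(A;\mc G)$ is the subgroup of $\Out^0(A)$ preserving each member up to conjugacy. We always enlarge $\mc G$ to contain every proper special subgroup that $O$ preserves. We use the following facts from \cite[Theorems D and E, Sections 2 and 3]{DW}.

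\begin{enumerate}
\item[(F1)] $O$ is generated by the inversions, transvections and extended partial conjugations it contains. (An extended partial conjugation conjugates a union $K$ of components of the complement of $\st(x)$ by $x$.)
\item[(F2)] For $A'\in\mc G$, restriction maps $O$ onto a group of the form $\Out^0(A';\mc G')$.
\item[(F3)] The normalizer of $A_\Theta$ is $A_{\Theta\cup\lk(\Theta)}$. The subgroup $A_{\geq v}$ generated by the vertices dominating $v$ is preserved by $\Out^0(A)$.
\item[(F4)] The transvection $v\mapsto vw$ preserves $A_\Theta$ if and only if $v\notin\Theta$ or $w\in\Theta$. An extended partial conjugation preserves $A_\Theta$ if and only if $x\in\Theta$, or $\Theta-\st(x)$ is contained in $K$ or disjoint from $K$.
\end{enumerate}
By (F1) and (F4), $\mc G$ is closed under intersections.

Let $R<A$ be a finite index normal subgroup. Inner automorphisms act on $\HH_1(R;\Q)$ through a finite group, and $\GL_d(\Z)$ is virtually torsion-free. Hence $\HH_1(R;\Q)$ is a module for a finite index subgroup of $O$. In this section, modules and equivariant maps are understood after passing to such a subgroup.

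\begin{prop}\label{prop:reduction}
The module $\HH_1(R;\Q)$ has a finite filtration in which each successive quotient is trivial or is a subquotient of a module of one of the following types.
\begin{enumerate}
\item[(i)] $\Q^W$, where $O$ acts through a surjection onto $\GL(\Z^W)$.
\item[(ii)] The module $H$ for a finite index normal subgroup of a nonabelian special subgroup $\Pi=\Pi_1*\dots*\Pi_k*F_m$, with $(k,m)\neq(1,0)$. Here the factors are special, the letters are vertices, and $O$ acts through a surjection onto $\mc A/\Inn(\Pi)$ with $\FR\leq\mc A\leq\FR^+$.
\end{enumerate}
If $A=A_\Gamma$ and $O=\Out^0(A_\Gamma)$, the letters in (ii), if there are any, form an independent domination class of $\Gamma$.
\end{prop}

\begin{proof}
We induct on the number of vertices. We may shrink $R$, since this replaces $\HH_1(R;\Q)$ by a module surjecting onto it.

If $A$ is abelian, then by (F1) the group $O$ is block triangular with diagonal blocks $\GL(\Z^W)$. This gives type (i).

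Next suppose that $A$ is nonabelian with nontrivial center $Z$, and write $A=Z\times A'$. Shrink $R$ to a product $R_1\times R_2$. Its homology is an extension of $\HH_1(R_2;\Q)$ by $\HH_1(R_1;\Q)$. The submodule is handled by (F2) and induction. For the quotient, $O$ maps onto $\Out^0(A';\mc G')$, where $\mc G'$ consists of the projections of members of $\mc G$; to lift an element, extend it by the identity on $Z$. So induction applies again.

Suppose that $A$ is centerless and some nontrivial member of $\mc G$ is normal. By (F3), $A$ is the product of this member and its centralizer, which is also in $\mc G$. Shrinking $R$ to a product, we conclude by (F2) and induction.

In the remaining case, $A$ is centerless and the normalizer of each nontrivial member of $\mc G$ lies in $\mc G$. If $v$ and $w$ are adjacent, then $w$ commutes with $A_{\geq v}$. So $A_{\geq v}$ is proper, and its normalizer is a member of $\mc G$ containing $v$ and $w$. Call a vertex a letter if it lies in no member of $\mc G$; letters are therefore isolated. On the other vertices, take the equivalence relation generated by lying in a common member. The classes are unions of components of the graph. They generate the factors of a decomposition $A=\Pi_1*\dots*\Pi_k*F_m$.

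If $(k,m)\neq(1,0)$, then $\FR$ maps into $O$, because each member of $\mc G$ lies in a factor. By (F4), each generator in (F1) preserves every factor up to conjugacy and lies in $\FR^+$. So $H$ has type (ii). The kernel of $\HH_1(R;\Q)\to H$ is the sum of the images of the modules $\HH_1(R\cap g\Pi_ig^{-1};\Q)$, to which (F2) and induction apply.

If $(k,m)=(1,0)$, let $X$ be the graph whose vertices are the conjugates of nontrivial members of $\mc G$ and whose edges are the proper inclusions. Since $\mc G$ is closed under intersections, its nontrivial members lie in one component of $X$. Each generator of $A$ fixes one of them, so $X$ is connected. If $gA_{\Theta'}g^{-1}\subseteq A_\Theta$, then $\Theta'\subseteq\Theta$, and retracting onto $A_\Theta$ shows that $g$ can be taken in $A_\Theta$. Hence $R\backslash X$ is finite. The preimage of $O$ in $\Aut(A)$ acts on $X$. The quotient of $\HH_1(R;\Q)$ by the homology of the vertex stabilizers is naturally a quotient of $\HH_1(R\backslash X;\Q)$, so it is a trivial module. The vertex stabilizers in $A$ are conjugates of members of $\mc G$, and we finish by (F2) and induction.

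For the last claim, note that each step passes to a submodule or quotient of $\HH_1(A;\Q)$ spanned by vertices. So the letters span an irreducible subquotient of $\HH_1(A_\Gamma;\Q)$. The composition factors of this module are the spans of the domination classes, and the inversions distinguish them. The letters are independent because they generate a free group.
\end{proof}

\section{The virtual representations of $\FR$}\label{sec:reps}

We use the notation of Section \ref{sub:relative}, with $G=\Pi/R$. A \emph{basis} of $\Pi$ is the image of the given letters and factors under an element of $\FR$. A \emph{corank one factor} is a subgroup generated by all the factors and all but one of the letters of some basis. For $r\in R$, let $\bar r$ be its class in $H$. For $A\leq\Pi$, let $H[A]$ be the $\Q[G]$-submodule generated by the $\bar r$ with $r\in R\cap A$. Let $H^\sep$ be the sum of the $H[A]$ over all corank one factors. Fix $\FR\leq\mc A\leq\FR^+$. Let $\rho$ be the action of $\mc A\cap\Aut(\Pi;R)$ on $H$, let $\Lambda$ be its image, and let $\Lambda_B$ be its image on $H_B$.

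\subsection{Cocycles}

Let $V$ be a finite-dimensional representation of $G$ in characteristic $0$. Let $Z(V)$ be the space of cocycles $c\colon\Pi\to V$, $c(gh)=c(g)+gc(h)$, which restrict to a coboundary on each factor. Since $G$ is finite, $c$ is a coboundary on a subgroup $A$ if and only if $c(R\cap A)=0$. For the same reason, restriction to $R$ gives a surjection
$$Z(V)\longrightarrow\Hom_G(H,V),\qquad c\longmapsto[c],$$
whose kernel is the space of coboundaries. Since $c(grg^{-1})=gc(r)$ for $r\in R$, the span of $c(R\cap A)$ is an $A$-submodule. Recording the values on the letters, and the vectors $u_i$ with $c(a)=au_i-u_i$ on $\Pi_i$, gives
\begin{equation}\label{eq:coords}
Z(V)\cong V^m\oplus\bigoplus_{i}V/V^{\Pi_i}.
\end{equation}
Thus $H_B=\Q^m$ for trivial $B$. For nontrivial $B=\Mat_r(D)$, with $D$ a division algebra, $H_B$ contains $B^{m-1}$, with equality exactly when the factors act trivially on $B$. In particular $\bG_B(\Q)\cong\SL_N(D^{op})$ with $N\geq(m-1)r$.

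\subsection{Twists}

Fix a basis and a vector $v\in V$. For a letter $x$, let $\delta_x(v)$ be the cocycle with value $v$ on $x$ which vanishes on the subgroup $A$ generated by the other letters and the factors. For a splitting $\Pi=A*A'$ obtained by dividing the letters and factors into two sets, let $\sigma_{A'}(v)$ be the cocycle which vanishes on $A$ and is $g\mapsto v-gv$ on $A'$. Note that $\sigma_A(v)+\sigma_{A'}(v)$ is a coboundary.

Let $r\in R\cap A$. A \emph{twist} is an automorphism $\tau$ which fixes $A$ and either sends $x$ to $rx$ or conjugates $A'$ by $r$. Twists lie in $\FR\cap\Aut(\Pi;R)$. In the two cases,
\begin{equation}\label{eq:twist}
c\circ\tau=c+\delta_x(c(r)),\qquad\qquad c\circ\tau=c+\sigma_{A'}(c(r)).
\end{equation}
Taking $V=H$ and $[c]=\mathrm{id}$, we get $\rho(\tau)=1+[\delta_x(\bar r)]$ or $\rho(\tau)=1+[\sigma_{A'}(\bar r)]$. In both cases $(\rho(\tau)-1)^2=0$.

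\subsection{The technical theorems}

\begin{theorem}\label{thm:arith}
If $m\geq3$ and $H^\sep_B=H_B$, then $\Lambda_B$ is commensurable with $\bG_B(\Z)$.
\end{theorem}

\begin{theorem}\label{thm:span}
There is an absolute constant $m_0$ such that, for $m\geq 3$, each of the three conditions in Theorem \ref{thm:product} implies $H^\sep_B=H_B$.
\end{theorem}

When $B$ is trivial, both theorems are clear. We assume from now on that $B$ is nontrivial, unless we say otherwise.

\section{Upper bound on the image}\label{sec:upper}

\begin{prop}\label{prop:upper}
The group $\Lambda_B\cap\bG_B$ has finite index in $\Lambda_B$ and lies in an arithmetic subgroup of $\bG_B$.
\end{prop}

\begin{proof}
Let $V$ be an irreducible unitary representation of $G$ belonging to $B$. For each surjection $q'\colon\Pi\to G$, the coordinates \eqref{eq:coords} give a Hermitian form on the corresponding cocycle space $Z_{q'}(V)$. A generator $\varphi$ of $\FR^+$ induces a map $Z_{q'}(V)\to Z_{q'\varphi}(V)$. This map changes at most one coordinate, applying an isometry to it and adding a linear function of the others. For instance, conjugating $\Pi_i$ by $w$ replaces $u_i$ by $wu_i-c(w)$. So the map preserves volume.

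An element of $\FR^+\cap\Aut(\Pi;R)$ fixes the coboundaries, so its determinant on $\Hom_G(H,V)$ has absolute value $1$. As $V$ varies, these determinants are the Galois conjugates of its reduced norm on $H_B$. The reduced norm is an algebraic integer because $\Lambda_B$ preserves a lattice. By Kronecker's theorem it is one of the finitely many roots of unity in the center of $B$.
\end{proof}

\section{Lower bound on the image}\label{sec:lower}

\subsection{Generating arithmetic groups}

We use the following special case of the main theorem of Benoist and Miquel \cite{BM}. Its last sentence goes back to Tits, Vaserstein, Raghunathan and Venkataramana; see \cite[Theorem 1]{Ven}.

\begin{theorem}\label{thm:BM}
Let $\bG$ be a $\Q$-simple algebraic group of real rank at least $2$, and let $U$ be the unipotent radical of a proper parabolic $\Q$-subgroup. Let $\Delta<\bG(\Z)$ contain a finite index subgroup of $U(\Z)$. If $\Delta$ is Zariski dense, then it has finite index in $\bG(\Z)$. This applies in particular if $\Delta$ also contains a finite index subgroup of the integer points of an opposite radical.
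\end{theorem}

\subsection{A preliminary lemma}

\begin{lemma}\label{lem:pos}
Let $V$ be a representation of $G$ over $\Q$ or $\C$. Let $A\leq\Pi$, and let $V'\subseteq V$ be an $A$-submodule.
\begin{enumerate}
\item[(a)] Suppose $c\in Z(V)$ maps $R\cap A$ into $V'$. Let $g,h\in A$ satisfy $c(h)=0$ and $c(g)\in(h-1)V+V'$. Then $c(g)\in V'$.
\item[(b)] Let $x,y\in A$ be two letters of a basis. If $\delta_x(v)$ and $\delta_y(v)$ both map $R\cap A$ into $V'$, then $v\in V'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in $V/V'$ with an $A$-invariant inner product. There $c(a)=(a-1)u$ for some $u$ and all $a\in A$. By hypothesis $hu=u$ and $(g-1)u=(h-1)u'$ for some $u'$. Hence $\langle(g-1)u,u\rangle=0$. Since $g$ is an isometry, $gu=u$, which proves (a).

For (b), $\delta_y(v)$ is a coboundary on $A$ modulo $V'$, so $v\in(y-1)V+V'$. Apply (a) with $c=\delta_x(v)$, $g=x$ and $h=y$.
\end{proof}

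\subsection{Stage 1: A unipotent radical in the image}

Let $\Pi_0$ be generated by the factors and all but two letters of some basis, and put $H_0=H[\Pi_0]$.

\begin{prop}\label{prop:radical}
For every $f\in\Hom_G(H,H_0)$ vanishing on $H_0$, there is an integer $N\geq1$ with $1+Nf\in\Lambda$.
\end{prop}

\begin{proof}
Let $V=H_0$. Let $M$ be the set of $c\in Z(V)$ such that $[c]$ vanishes on $H_0$ and $1+N[c]\in\Lambda$ for some $N\geq1$. This is a $\Q$-subspace containing the coboundaries. Suppose a twist $\tau$ fixes $\Pi_0$ or conjugates it by an element of $R$. Then $\rho(\tau)$ is the identity on $H_0$, so $\rho(\tau)^{-1}[c]\rho(\tau)=[c\circ\tau]$. Thus $M$ is invariant under $\tau$.

Call $(y,z)$ a \emph{pair} if it is obtained from the two remaining letters by a sequence of the following moves: swap them, invert one, or multiply one on either side by an element of the subgroup generated by $\Pi_0$ and the other. Let $S=\{\bar r\mid r\in R\cap\Pi_0\}$. For a pair $(y,z)$, make the following definitions.
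\begin{itemize}
\item $A_z=\langle\Pi_0,z\rangle$, and $V_z$ is the $A_z$-submodule of $V$ generated by $S$ and by the sets $c(R\cap A_z)$ for $c\in M$.
\item $V_{y,z}$ is the span of the sets $c(R\cap\langle y,z\rangle)$ for $c\in M$.
\item $\sigma_{y,z}=\sigma_{\langle y,z\rangle}$, for the splitting $\Pi_0*\langle y,z\rangle$.
\end{itemize}
We claim that
\begin{equation}\label{eq:rules}
\delta_y(V_z)\subseteq M,\qquad \sigma_{y,z}(V_{y,z})\subseteq M.
\end{equation}
For $a\in A_z$ and $r\in R\cap\Pi_0$, the twist $y\mapsto ara^{-1}y$ shows that $\delta_y(a\bar r)\in M$. The rest of \eqref{eq:rules} follows from \eqref{eq:twist} and the invariance of $M$, using twists of $y$ and twists conjugating $\Pi_0$.

For a subspace $U\subseteq V$, let $[\Pi_0,U]$ be the span of all $(a-1)u$ with $a\in\Pi_0$ and $u\in U$. This is a $\Pi_0$-submodule with no fixed vectors, so it equals $[\Pi_0,[\Pi_0,U]]$.

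\medskip\noindent\textbf{Step 1.} \emph{The space $V^\sharp=[\Pi_0,V_z]$ does not depend on the pair.}

Let $v\in V_z$ and $a\in\Pi_0$. The cocycle $\delta_y((a-1)v)$ lies in $M$. Lemma \ref{lem:pos}(a), with $A=A_y$, $g=y$ and $h=a$, gives $(a-1)v\in V_y$. So $[\Pi_0,V_z]\subseteq[\Pi_0,V_y]$, and equality holds by symmetry. Each move preserves one of the subgroups $A_y$, $A_z$, so the claim follows.

Let $W$ be the span of $S$ and $V^\sharp$. It lies in $V_z$ for every pair. Now fix a pair $(y,z)$, and let $T$ be the $\langle y,z\rangle$-submodule generated by $W$.

\medskip\noindent\textbf{Step 2.} \emph{Both $\delta_y(T)$ and $\delta_z(T)$ lie in $M$.}

Let $v\in W$. Then $\delta_y(v),\delta_z(v)\in M$, so $v\in V_{y,z}$ by Lemma \ref{lem:pos}(b). Let $w\in\langle y,z\rangle$. Consider the pair $(y',z')=(w^{-1}yw,w^{-1}zw)$ and the cocycle $c=\delta_{y'}(v)\in M$. We compute
$$c(y)=wv+(1-y)c(w),\qquad c(z)=(1-z)c(w).$$
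Thus $c=\delta_y(wv)+\sigma_{y,z}(c(w))$. The vector $c(w)$ lies in the $\langle y,z\rangle$-submodule generated by $v$, hence in $V_{y,z}$. By \eqref{eq:rules}, $\delta_y(wv)\in M$. The argument for $z$ is the same.

\medskip\noindent\textbf{Step 3.} \emph{The space $T$ is $\Pi_0$-invariant.}

Let $v\in T$ and $a\in\Pi_0$. For the pair $(y,za)$, the cocycles $\delta_y(v)$ and $\delta_{za}(v)$ are the same as the cocycles $\delta_y(v)$ and $\delta_z(v)$ of Step 2. So $v\in V_{y,za}$ by Lemma \ref{lem:pos}(b), and $\sigma_{y,za}(v)\in M$. This holds for $a=1$ too. Hence $M$ contains
$$c=\sigma_{y,za}(v)-\sigma_{y,z}(v)=\delta_z\bigl(z(1-a)v\bigr).$$
Here $c(a)=0$ and $c(z^{-1})=(a-1)v$. Lemma \ref{lem:pos}(a), with $A=A_z$, $g=z^{-1}$ and $h=a$, gives $(a-1)v\in V_z$. Therefore $[\Pi_0,T]\subseteq[\Pi_0,V_z]=V^\sharp\subseteq T$.

\medskip
So $T$ is a $G$-submodule containing $S$, and $T=V$. The map $f$ equals $[c]$ for a cocycle $c$ which is a coboundary on $\Pi_0$. We may assume that $c$ vanishes on $\Pi_0$. Then $c\in\delta_y(V)+\delta_z(V)\subseteq M$.
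\end{proof}

\subsection{Stage 2: Irreducibility}

\begin{prop}\label{prop:irred}
Let $m\geq3$, and let $V$ be an irreducible complex representation of $G$. Let $M\subsetneq Z(V)$ be a subspace which contains the coboundaries and is invariant under all twists. Then $[c]$ vanishes on $H^\sep$ for every $c\in M$.
\end{prop}

\begin{proof}
Take any basis and any three of its letters $x_1,x_2,x_3$. Let $A_i$ be the corank one factor omitting $x_i$, and let $A_{ij}$ be the subgroup omitting $x_i$ and $x_j$. Let $V_i$ be the span of the sets $c(R\cap A_i)$ for $c\in M$. We must show that $V_1=0$.

By \eqref{eq:twist}, $\delta_{x_i}(V_i)\subseteq M$. By Lemma \ref{lem:pos}(b), $V_1\cap V_2\subseteq V_3$, and likewise after permuting indices. So the three pairwise intersections are a single space $V_*$. It is invariant under $A_{12}$, $A_{13}$ and $A_{23}$, hence under $\Pi$.

Suppose $V_*=V$. Consider any letter other than $x_1,x_2$, or any factor, and let $A$ be its complement in the basis. By Lemma \ref{lem:pos}(b), the sets $c(R\cap A)$ span $V$. By \eqref{eq:twist}, $M$ contains $\delta_x(V)$ for every letter $x$ and $\sigma_{\Pi_i}(V)$ for every factor. These span $Z(V)$, a contradiction. So $V_*=0$.

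For $v\in V_1$ and $a\in A_{12}$, Lemma \ref{lem:pos}(a) applied to $\delta_{x_1}((a-1)v)$ gives $(a-1)v\in V_2\cap V_1=0$. The same holds for $A_{13}$, so $A_1$ acts trivially on $V_1$. Let $c\in M$, and compose $c|_{A_1}$ with the equivariant projection onto $V^{A_1}$. The result is a homomorphism which agrees with $c$ on $R\cap A_1$. It vanishes on $R\cap A_{12}$ and on $R\cap A_{13}$, because $c$ maps these subgroups into $V_*$. So it vanishes on $A_{12}$ and $A_{13}$, which generate $A_1$. Thus $V_1=0$.
\end{proof}

\subsection{Stage 3: Arithmeticity}

\begin{prop}\label{prop:generic}
Theorem \ref{thm:arith} holds if $\bG_B$ has real rank at least $2$ and $H[\Pi_0]_B\neq0$ for some choice of $\Pi_0$.
\end{prop}

\begin{proof}
The submodule $H[\Pi_0]_B$ is proper in $H_B$. Indeed, the cocycles vanishing on $\Pi_0$ form a space of dimension $2\dim V$, so they are not all coboundaries. Let $U$ be the unipotent radical of the stabilizer of this submodule. By Proposition \ref{prop:radical}, $\Lambda_B$ contains a finite index subgroup of $U(\Z)$. By Proposition \ref{prop:upper} and Theorem \ref{thm:BM}, it remains to prove that $\Lambda_B\cap\bG_B$ is Zariski dense.

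The complex Lie algebra of $\bG_B$ is the sum of the algebras $\mathfrak{sl}_V=\mathfrak{sl}(\Hom_G(H,V))$, over the irreducible complex representations $V$ belonging to $B$. Let $\mathfrak h$ be the Lie algebra of the Zariski closure. It contains $\rho(\tau)-1$ for each twist $\tau$. It also contains the Lie algebra of $U$, which is a sum of nonzero nilradicals $\mathfrak u_V\subset\mathfrak{sl}_V$ of maximal parabolic subalgebras.

By Proposition \ref{prop:irred} and the hypothesis $H_B^\sep=H_B$, the projection of $\mathfrak h$ to $\mathfrak{sl}_V$ acts irreducibly. So this projection is semisimple, and it is closed under adjoints for some Hermitian form. It contains $\mathfrak u_V$ and its adjoint, which together generate $\mathfrak{sl}_V$. Then $\mathfrak h\cap\mathfrak{sl}_V$ is a nonzero ideal of $\mathfrak{sl}_V$, so $\mathfrak h\supseteq\mathfrak{sl}_V$ for every $V$.
\end{proof}

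\section{Three letters and some finite groups}\label{sec:three}

We now treat the cases not covered by Proposition \ref{prop:generic}. By \eqref{eq:coords} applied to $\Pi_0$, we have $H[\Pi_0]_B=0$ only if $m=3$, the factors act trivially on $B$, and the letter in $\Pi_0$ fixes no nonzero element of $B$. The group $\bG_B$ has real rank one only if $m=3$, the factors act trivially, and $B$ is $\Q$, an imaginary quadratic field, or a definite quaternion algebra over $\Q$.

In both situations we may discard the factors and assume $\Pi=F_3$. We use the same symbol for an element of $F_3$ and its image in $B$. Let $\bar G$ be the image of $F_3$ in $B^\times$, and let $B[A]$ be the subalgebra spanned by a subgroup $A$. We regard $\Lambda_B$ as a subgroup of $\GL_2(B)$ through its action on $\Hom_G(H,B)$, a free right $B$-module of rank $2$. We write $E_{ij}$ for the matrix units and $e_{ij}(b)=1+bE_{ij}$.

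We use two facts about generating tuples. In a finite solvable group with $d$ generators, all generating $n$-tuples with $n>d$ are Nielsen equivalent \cite{Dun}. Also, $\Aut(F_3)$ acts transitively on the normal subgroups of $F_3$ with quotient $\mathrm{PSL}_2(\mathbb F_5)$ \cite{Gil}.

\begin{lemma}\label{lem:small}
Suppose that for every rank two free factor $A<F_3$, each simple factor of $B[A]$ is a field or a totally definite quaternion algebra. Then $\bar G$ is cyclic or embeds in $\SL_2(\C)$, and some primitive element maps to $1$ in $\bar G$.
\end{lemma}

\begin{proof}
In such an algebra, $x+x^{-1}$ is central whenever $x$ has finite order. So for each primitive $x$, the element $x+x^{-1}$ commutes with a whole basis and is central in $B$. Let $V$ be an irreducible complex representation belonging to $B$, and let $y_i=x_i-x_i^{-1}$. Applying the above to $x_i$ and $x_ix_j$ shows that each $y_iy_j+y_jy_i$ acts on $V$ as a scalar. So $\mathrm{End}(V)$ is a quotient of a Clifford algebra on three generators, and $\dim V\leq2$.

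If $\dim V=1$, then $\bar G$ is cyclic. If $\dim V=2$, each nonscalar primitive element has determinant $1$. So does a scalar $x_i$, since $x_ix_j$ is a nonscalar primitive element for some $j$. Thus $\bar G<\SL_2(\C)$. It follows that $\bar G$ is either solvable with two generators or $\SL_2(\mathbb F_5)$. By the two facts above, two elements of some basis generate $\bar G$. Multiplying the third by a word in these two makes its image trivial.
\end{proof}

\subsection{No primitive element has a fixed vector}

\begin{prop}\label{prop:nofix}
If $x-1$ is invertible in $B$ for every primitive $x\in F_3$, then $\Lambda_B$ is commensurable with $\bG_B(\Z)$.
\end{prop}

\begin{proof}
Write $B_1=B[\langle x_2,x_3\rangle]$ and $B_2=B[\langle x_1,x_3\rangle]$. By Lemma \ref{lem:small}, we may choose the basis so that $B_1$ has a simple factor $E$ which is neither a field nor a totally definite quaternion algebra. Then $\SL_1(E)$ has noncompact real points, and $\SL_2(E)$ and $\SL_2(B)$ have real rank at least $2$.

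Each class in $\Hom_G(H,B)$ has a unique representative with $c(x_3)=0$. Write $c(x_i)=(x_i-1)u_i$ for $i=1,2$, and use $(u_1,u_2)$ as coordinates. Let $X^+$ be the $\Q$-space of those $b\in B$ with $e_{12}(Nb)\in\Lambda_B$ for some $N\geq1$. Define $X^-$ in the same way using $e_{21}$.

Conjugating $x_1$ by $r\in R\cap\langle x_2,x_3\rangle$ acts as $e_{12}(-c_0(r))$, where $c_0=\delta_{x_2}(x_2-1)$. The elements $c_0(r)$ span a left ideal of $B_1$. By Lemma \ref{lem:pos}(a), with $g=x_2$ and $h=x_3$, this ideal contains the unit $x_2-1$. So $B_1\subseteq X^+$, and similarly $B_2\subseteq X^-$. In particular $X^+$ and $X^-$ both contain $1$, and together they generate $B$.

View $\SL_2(E)$ as a subgroup of $\SL_2(B)$, acting as the identity on the complement of the unit of $E$. For $N\geq 1$, the group $e_{12}(E)$ and its conjugate by $e_{21}(N)$ are opposite unipotent radicals in $\SL_2(E)$. By Theorem \ref{thm:BM}, $\Lambda_B$ contains an arithmetic subgroup of $\SL_2(E)$. So it contains $\diag(u,u')$ for all $u,u'$ in an arithmetic subgroup of $\SL_1(E)$. That subgroup is Zariski dense by Borel's theorem, so the differences of its elements span $E$. Hence $X^+$ and $X^-$ are stable under left and right multiplication by $E$.

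\medskip\noindent\textbf{Case 1:} $E$ contains an idempotent $\epsilon$ different from $0$ and from the unit of $B$.

Let $\epsilon'=1-\epsilon$. Consider the $\Q$-space of matrices $y\in\Mat_2(\epsilon B\epsilon')$ with $1+Ny\in\Lambda_B$ for some $N\geq 1$. Conjugating by elementary matrices shows that it is stable under left multiplication by $\epsilon X^+\epsilon E_{12}$ and $\epsilon X^-\epsilon E_{21}$. It is likewise stable under right multiplication by $\epsilon'X^+\epsilon'E_{12}$ and $\epsilon'X^-\epsilon'E_{21}$. Since $1\in X^\pm$, this space is $\Mat_2(Y)$ for a subspace $Y\subseteq\epsilon B\epsilon'$, and
$$\epsilon X^\pm\epsilon'\subseteq Y,\qquad \epsilon X^\pm Y\subseteq Y,\qquad YX^\pm\epsilon'\subseteq Y.$$
Define $Y'\subseteq\epsilon'B\epsilon$ symmetrically. For $y\in Y$ and $y'\in Y'$, the commutator of $1+yE_{11}$ and $1+y'E_{12}$ is $e_{12}(yy')$. Thus $YY'\subseteq X^+$, and so $YY'Y\subseteq Y$.

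Take a product $\epsilon b_1\cdots b_j\epsilon'$ with $b_i\in X^+\cup X^-$, and insert $1=\epsilon+\epsilon'$ between consecutive terms. By the inclusions above, every summand lies in $Y$. So $Y=\epsilon B\epsilon'$, and symmetrically $Y'=\epsilon'B\epsilon$. The groups $1+\Mat_2(Y)$ and $1+\Mat_2(Y')$ are opposite unipotent radicals in $\SL_2(B)$, and Theorem \ref{thm:BM} applies.

\medskip\noindent\textbf{Case 2:} there is no such idempotent, so that $E=B_1$.

Put $X=X^-$. It is an $E$-bimodule containing the powers of $x_1$. Choose $N\geq 1$ with $e_{12}(N)\in\Lambda_B$. In a suitable basis of $\Q^2$, the matrix $E_{21}$ and its conjugate by $e_{12}(N)$ become rational multiples of $E_{21}$ and $E_{12}$. In that basis $X^+=X^-=X$.

Let $g$ be a power of $x_1$. Then $Eg$ and $g^{-1}E$ lie in $X$. The groups $e_{12}(Eg)$ and $e_{21}(g^{-1}E)$ are opposite unipotent radicals in the conjugate of $\SL_2(E)$ by $\diag(1,g)$. As before, $\Lambda_B$ contains $\diag(1,g^{-1}ug)$ for $u$ in an arithmetic subgroup of $\SL_1(E)$. So $X$ is stable under left multiplication by $g^{-1}Eg$. The algebra $B_0$ generated by all these conjugates contains $x_2$ and $x_3$ and is normalized by $x_1$. Hence $B=\sum_jB_0x_1^j\subseteq X$, and Theorem \ref{thm:BM} applies.
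\end{proof}

\subsection{Real rank one}

\begin{prop}\label{prop:rankone}
If $\bG_B$ has real rank one, then $\Lambda_B$ is commensurable with $\bG_B(\Z)$.
\end{prop}

\begin{proof}
Replacing $G$ by $\bar G$ changes $\Lambda_B$ only up to finite index. The group $\bar G$ is cyclic of order $2$, $3$, $4$ or $6$, or it is $Q_8$, the dicyclic group $Q_{12}$, or $\SL_2(\mathbb F_3)$. Let $\mc O\subset B$ be the $\Z$-span of $\bar G$. Write $\mu(J)$ for the covering radius of a lattice $J$ in $B\otimes\R$, with its usual absolute value. We first find lattices $J^\pm$ with
$$e_{12}(J^+)\subseteq\Lambda_B,\qquad e_{21}(J^-)\subseteq\Lambda_B,\qquad\mu(J^+)\mu(J^-)\leq1.$$
By \cite{Dun}, there is a basis $x,y,z$ in which $z$ maps to $1$ and $(x,y)$ maps to any prescribed generating pair of $\bar G$.

If $\bar G$ is cyclic, let $y$ map to $1$ as well. Normalize $c(x)=0$ and use the coordinates $(c(y),c(z))$. Twisting $y$ by the conjugates $x^jzx^{-j}$, and $z$ by the conjugates $x^jyx^{-j}$, gives $J^\pm=\mc O$. Here $\mu(\mc O)<1$.

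Otherwise, choose $x$ of order $4$ and $y$ of even order. Normalize $c(y)=0$, write $c(x)=(x-1)u$, and use the coordinates $(u,c(z))$. If $y^j$ maps to $-1$, then $r=x^2y^j$ lies in $R$ and $c(r)=-2u$. Twisting $z$ by conjugates of $r$ gives $J^-=2\mc O$. Conjugating $z$ by $g\in\langle x,y\rangle$ acts as $\diag(1,g)$. Combining this with the twists $x\mapsto zx$ and $y\mapsto zy$ gives
$$J^+=(x-1)^{-1}\mc O+(y-1)^{-1}\mc O.$$
For $\SL_2(\mathbb F_3)$, the ring $\mc O$ is the Hurwitz order and $\mu(\mc O)^2=1/2$. For $Q_{12}$, it is the orthogonal sum of two hexagonal lattices and $\mu(\mc O)^2=2/3$. Since $|x-1|=\sqrt2$, in both cases $\mu(J^+)\mu(J^-)\leq\sqrt2\,\mu(\mc O)^2<1$. For $Q_8$, we have $J^-=2\Z^4$ and $J^+=\frac12D_4$, with covering radii $2$ and $\frac12$.

Now $\bG_B(\R)$ acts on the real hyperbolic space with boundary $(B\otimes\R)\cup\{\infty\}$. The element $e_{12}(b)$ adds $b$ to a boundary point $\xi$, and $e_{21}(b)$ adds $b$ to $\xi^{-1}$. Let $o$ be the point at height $1$ above $0$. The Dirichlet domain of $e_{12}(J^+)$ at $o$ is the vertical prism over the Voronoi cell of $J^+$. The Dirichlet domain of $e_{21}(J^-)$ is the image under inversion of the prism for $J^-$. Their intersection is a finite-sided convex polyhedron, and its translates by $\Lambda_B\cap\bG_B$ cover the space.

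An ideal point $\xi\neq0,\infty$ of this polyhedron satisfies $|\xi|\leq\mu(J^+)$ and $|\xi|^{-1}\leq\mu(J^-)$. This forces $|\xi|=\mu(J^+)$, so $\xi$ is a vertex of the Voronoi cell. Thus the polyhedron has finitely many ideal points, and so it has finite volume. Hence $\Lambda_B\cap\bG_B$ is a lattice, and Proposition \ref{prop:upper} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arith}]
Combine Propositions \ref{prop:generic}, \ref{prop:nofix} and \ref{prop:rankone}.
\end{proof}

\section{Generating homology by corank one factors}\label{sec:span}

To prove Theorem \ref{thm:span}, let $V$ be an irreducible real representation belonging to $B$. We must show that a cocycle $c\in Z(V)$ which is a coboundary on every corank one factor is a coboundary.

\subsection{Conditions 1 and 3}

Suppose $k=0$, and view $F_m$ as the fundamental group of a sphere with $m+1$ punctures. Boggi, Putman and Salter prove that the rational homology of a finite cover of a punctured surface is spanned by lifts of loops lying in embedded pairs of pants \cite[Theorem D and the remark after it]{BPS}. In our surface, a pair of pants carries either a free factor of rank two or a subgroup generated by a simple loop. Since $m\geq3$, this subgroup lies in a corank one factor. So $H^\sep=H$.

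Under condition 3, write $\Pi=\Pi_0*\langle y,z\rangle$ with $V^{\Pi_0}=0$. The cocycle $c$ is the coboundary of one vector on $\langle\Pi_0,y\rangle$ and of another on $\langle\Pi_0,z\rangle$. Their difference is fixed by $\Pi_0$, so they are equal.

\subsection{A fixed point lemma}

Let $\Pi'=\Pi_1*\dots*\Pi_k$. Let $\iota(w)$ denote conjugation of all of $\Pi$ by $w$. Let $P<\FR$ be generated by $\iota(F_m)$ and by $\SAut(F_m)$, the latter acting trivially on $\Pi'$. For $S\subseteq\{1,\dots,m\}$ and $a\in\Pi'$, let $t_S(a)$ multiply $x_i$ on the right by $a$ for each $i\in S$. Let $T_S=t_S(\Pi')$ and $T=T_1\times\dots\times T_m$. Let $\mc K=\langle P,T\rangle$.

If $j\in S$, replacing $x_i$ by $x_ix_j^{-1}$ for $i\in S-j$ shows that $T_S$ is conjugate to $T_j$. So all the $T_S$ with $S\neq\emptyset$ are conjugate under $\SAut(F_m)$.

\begin{lemma}\label{lem:fixed}
There is an absolute constant $m_0$ such that the following holds for $m\geq m_0$. Every finite-dimensional real representation of $\mc K$ in which $P$ and $T$ have finite image preserves an inner product.
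\end{lemma}

\begin{proof}
Let $X$ be the symmetric space of inner products. It is nonpositively curved, and the fixed sets $X^P$, $X^T$ and $X^{T_S}$ are nonempty totally geodesic submanifolds. For a subgroup $L$ acting orthogonally on a vector space, let $e_L$ be the projection onto the fixed vectors. For $p\in X^P$, let $\delta(p)=d(p,X^{T_1})$. This equals $d(p,X^{T_S})$ for every $S\neq\emptyset$. We show that the gradient of $\delta$ on $X^P$ has norm at least $1/4$ wherever $\delta>0$.

Fix such a point $p$. Let $o$ be the nearest point of $X^T$, and let $v=\log_op$, so that $e_Tv=0$. The map $\log_o$ is $1$-Lipschitz and $T$-equivariant. Hence $|(1-e_{T_S})v|\leq\delta(p)$ for all $S$. Decompose $v$ orthogonally as $\sum v_i$, where $v_i=e_{T_1}\cdots e_{T_{i-1}}(1-e_{T_i})v$. The projections used here commute with $T$.

For any vector $\xi$, the average of $|t_S(a)\xi-\xi|^2$ over $a$ is $2|(1-e_{T_S})\xi|^2$. If $i\notin S$, then $t_i(a)=t_S(a)^{-1}t_{S\cup i}(a)$, and the triangle inequality gives
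$$|v_i|\leq|(1-e_{T_S})v_i|+|(1-e_{T_{S\cup i}})v_i|.$$
Squaring and averaging over $S$ shows that $|v_i|^2$ is at most $4$ times the average of $|(1-e_{T_S})v_i|^2$ over all subsets $S$. Summing over $i$ gives $d(p,o)=|v|\leq2\delta(p)$.

Let $u_i$ be the unit tangent vector at $p$ pointing to the nearest point of $X^{T_i}$, and let $u=\frac1m\sum u_i$. The distance to $X^{T_i}$ is convex, has gradient $-u_i$ at $p$, and vanishes at $o$. So $\langle u_i,\log_po\rangle\geq\delta(p)$ for each $i$. It follows that
$$|u|\geq\tfrac12.$$

A Nielsen transvection of $F_m$ commutes with all but two of the $T_i$, so it moves $u$ by at most $4/m$. Likewise $\iota(x_1)$ moves $u$ by at most $2/m$. By the explicit bound in \cite{KKN}, the Kazhdan constant of $\SAut(F_m)$ with respect to the Nielsen transvections is at least $\kappa/\sqrt m$ for $m\geq6$, with $\kappa>0$ absolute. So $\xi=e_{\SAut(F_m)}u$ satisfies
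$$|u-\xi|=O(m^{-1/2}),\qquad \eta:=|\iota(x_1)\xi-\xi|=O(m^{-1/2}).$$

The function $\theta(w)=\langle\iota(w)\xi,\xi\rangle$ on $F_m$ is $\SAut(F_m)$-invariant. Hence $\iota(w)$ moves $\xi$ by exactly $\eta$ for every primitive $w$. An element of a corank one free factor of $F_m$ is a product of two primitive elements, so it moves $\xi$ by at most $2\eta$. Let $e$ and $e'$ be the projections onto the fixed vectors of $\iota(\langle x_2,\dots,x_m\rangle)$ and of $\iota(\langle x_1,\dots,x_{m-1}\rangle)$.

Since $\theta$ is invariant under conjugation, it extends to a positive trace on the finite-dimensional algebra spanned by $\iota(F_m)$. On projections, such a trace is a nonnegative combination of ranks in the simple modules, so it is subadditive on joins. Therefore
$$|\xi-e_{\iota(F_m)}\xi|^2=\theta(1-e\wedge e')\leq\theta(1-e)+\theta(1-e')\leq8\eta^2.$$
As $\iota(F_m)$ is normal in $P$, we have $e_{\iota(F_m)}\xi=e_Pu$. So $|e_Pu|\geq\frac12-O(m^{-1/2})$, with an absolute implied constant. This is at least $\frac14$ when $m$ is large. The $u_i$ lie in one $P$-orbit, so $e_Pu=e_Pu_1$. This vector is minus the gradient of $\delta$ on $X^P$, and the claim is proved.

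Finally, fix $p_0\in X^P$ and minimize the proper function $\delta+\frac18d(\cdot,p_0)$ on $X^P$. By the gradient bound, $\delta$ vanishes at a minimum. That point is fixed by $P$ and $T_1$, which generate $\mc K$.
\end{proof}

\subsection{Condition 2}

Let $m\geq m_0$. For each $q'$ in the finite orbit $q\circ\mc K$, consider the cocycles $\Pi\to V$, for the action through $q'$, which are coboundaries on every corank one factor. Let $\mc Z$ be the direct sum of these spaces. The group $\mc K$ acts on $\mc Z$ by precomposition. Let $R_0$ be the intersection of the kernels of the $q'$.

Each of these cocycles is a coboundary on $\Pi'$. It is also a coboundary on every corank one free factor of $F_m$, and hence on $F_m$ by the case $k=0$. It follows that the following automorphisms act trivially on $\mc Z$:
\begin{itemize}
\item $t_i(a)$ for $a\in R_0\cap\Pi'$,
\item $\iota(w)$ for $w\in R_0\cap F_m$,
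\item the elements of $\SAut(F_m)$ fixing every $q'$.
\end{itemize}
Thus $P$ and $T$ have finite image, and by Lemma \ref{lem:fixed} the action of $\mc K$ is orthogonal.

The group $\mc K$ contains $t_1(a)\iota(x_1)t_1(a)^{-1}=\iota(x_1a)$, so it contains all inner automorphisms. For $r\in R_0$, the automorphism $\iota(r)$ adds to $c$ the coboundary $g\mapsto(1-g)c(r)$, and it fixes coboundaries. So it acts unipotently. Being orthogonal, it acts trivially. Hence $c(r)\in V^G=0$. So $c$ vanishes on $R_0$ and is a coboundary. This completes the proof of Theorem \ref{thm:span}. \qed

\section{Proof of the Main Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Combine Theorems \ref{thm:arith} and \ref{thm:span}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
The first assertion is the case $k=0$ of Theorem \ref{thm:product}. Let $n\geq4$. For every $B$, including the trivial factor, $H[\Pi_0]_B$ is a nonzero proper submodule of $H_B$. By Proposition \ref{prop:radical}, the elements of $\Lambda$ acting trivially on all other isotypic components form an infinite normal subgroup of $\Lambda_B$. By the Margulis normal subgroup theorem \cite{Mar}, it has finite index.
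\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $\Out(A_\Gamma)$ is not large. Apply Proposition \ref{prop:reduction} to $O=\Out^0(A_\Gamma)$ and $R$. We first examine the modules that occur.

Type (i) with $|W|=2$, or type (ii) with $m=2$, would give a surjection $O\to\GL_2(\Z)$. So these do not occur.

Next suppose a module of type (ii) has $m=3$, or has $m\leq1$ and $k+m\geq3$. Choose three of the letters and factors, including all the letters. Choose a homomorphism $\Pi\to\{\pm1\}$ which is nontrivial on exactly these three, and let $V$ be the sign representation. A class in $\Hom_G(H,V)$ is given by a triple $(u_1,u_2,u_3)$ modulo the diagonal, where $c$ is the coboundary of $u_i$ on the $i$th chosen piece. Pick $a_i$ in the $i$th piece mapping to $-1$. The twist conjugating the first piece by $a_2a_3$ adds $2(u_2-u_3)$ to $u_1$, and symmetrically there is a twist adding $2(u_1-u_3)$ to $u_2$. So a finite index subgroup of $O$ maps onto a subgroup of $\GL_2(\Z)$ containing a nonabelian free group. This makes $O$ large, so these modules do not occur either.

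If $(k,m)$ is $(2,0)$ or $(1,1)$, the generators of $\FR^+$ preserve the one-edge splitting of $\Pi$. Then $H$ is the homology of a finite graph on which the automorphisms act, and the action on $H$ has finite image.

Every other module of type (ii) has $m\geq4$. Its letters form an independent domination class, so $m\geq m_0$, and Theorem \ref{thm:product} applies to each of its isotypic components.

We conclude that there are finitely many groups $\bG_i=\SL_{N_i}(D_i)$ with $N_i\geq3$, and a finite index subgroup of $O$ mapping onto an arithmetic subgroup of each $\bG_i$, such that the common kernel acts unipotently on $\HH_1(R;\Q)$. Let $\Delta$ be the image of this subgroup in $\GL(\HH_1(R;\Q))\times\prod_i\bG_i$, and let $\mathbf H$ be its Zariski closure. After passing to finite index, $\mathbf H$ is connected and the projections of $\Delta$ to the $\bG_i$ are torsion-free. Images of arithmetic groups under surjective $\Q$-morphisms are arithmetic, so it suffices to prove the conclusion for $\Delta$.

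Choose a maximal set $J$ of indices for which the projection of $\Delta$ to $\bG_J=\prod_{i\in J}\bG_i$ is an arithmetic subgroup of $\bG_J$. Let $\Delta_0$ be the kernel of this projection. For $i\notin J$, the image of $\Delta_0$ in $\bG_i$ is normal in an arithmetic subgroup, and it has infinite index by maximality. By the normal subgroup theorem it is trivial. So $\Delta_0$ is unipotent, and it has finite index in the integer points of its Zariski closure $\mathbf U$.

The map $\Delta/\Delta_0\to(\mathbf H/\mathbf U)(\Q)$ has Zariski dense image. By Margulis superrigidity \cite[Chapter VIII]{Mar}, applied to each factor of $\bG_J$, it agrees on a finite index subgroup with a surjective $\Q$-morphism $\bG_J\to\mathbf H/\mathbf U$. So the image of $\Delta$ in $\mathbf H/\mathbf U$ is arithmetic. Therefore $\Delta$ has finite index in $\mathbf H(\Z)$, and $\mathbf H/\mathbf U$ is a quotient of $\bG_J$.
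\end{proof}

\section{The condition on $\Gamma$}\label{sec:conditions}

The hypothesis on domination classes is used only to invoke Theorem \ref{thm:span}. Theorem \ref{thm:main} would hold for all graphs if $H^\sep=H$ for free products with $k\geq1$ and $4\leq m<m_0$. We do not know whether this is true. The hypothesis can be dropped when $A_\Gamma/R$ is abelian. In that case all the covers arising in Proposition \ref{prop:reduction} are abelian, and condition 3 of Theorem \ref{thm:product} holds for every nontrivial $B$.

To apply Theorem \ref{thm:main}, one does not have to decide whether $\Out(A_\Gamma)$ is large. The proof gives the second alternative whenever the small modules excluded in it are absent, and this can be read off from the graph. For example, let $A_\Gamma=\Z^3*\dots*\Z^3*F_m$ with $m\geq m_0$. The only modules that occur are the standard modules for the copies of $\GL_3(\Z)$ and the module $H$ of this free product. So the image on the first homology of every finite regular cover is arithmetic. This includes the covers that are nontrivial on the factors $\Z^3$, where partial conjugations of those factors contribute to the image.

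\end{document}
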